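\documentclass[11pt, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Analytic vectors and Iwasawa cohomology]{On analytic vectors and Iwasawa cohomology over $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fB}{\mathbf{B}}
\newcommand{\Bdr}{\fB_{\mathrm{dR}}}
\newcommand{\Bcris}{\fB_{\mathrm{cris}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
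\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\gi}{\mathfrak{i}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}

\begin{document}
\begin{abstract}
We prove that the analytic Iwasawa cohomology of any equivariant vector bundle on the Fargues--Fontaine curve, along any infinitely ramified $p$-adic Lie extension, is a perfect complex over the distribution algebra and is dual to derived locally analytic vectors. The main step is a sharp bound for the dimension of the space of locally analytic global sections of such a bundle. We also show that the derived locally analytic vectors of every almost $\CC_p$-representation are admissible, and we determine when the higher ones vanish.
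\end{abstract}
\maketitle

\section*{Introduction}

Fix a finite extension $K$ of $\QQ_p$ and an infinitely ramified Galois extension $K_\infty/K$ whose group $\Gamma$ is a $p$-adic Lie group. Put $H=\Gal(\overline K/K_\infty)$. A $p$-adic representation $V$ of $G_K$ can be studied along this tower through its Iwasawa cohomology, which is a perfect complex over the Iwasawa algebra. Dually one can use the groups $H^i(H,V)$. These are admissible Banach representations of $\Gamma$, so their locally analytic vectors are dense and their higher derived locally analytic vectors vanish \cite{ST03,RJRC22}.

In $p$-adic Hodge theory $V$ is replaced by a $(\varphi,\Gamma)$-module over the cyclotomic Robba ring, or equivalently by a $G_K$-equivariant vector bundle $\cE$ on the Fargues--Fontaine curve $X$ \cite{Ber08,FF18}. The local conditions of non-ordinary Iwasawa theory are objects of this kind \cite{Pot13}. In general they have no integral structure. The groups $W=H^i(X,\cE)$ are almost $\CC_p$-representations in the sense of Fontaine, a typical one being $U_n=(\Bcris^+)^{\varphi=p^n}$, and $W^H$ is in general not admissible. One therefore passes to the algebra $D$ of locally analytic distributions on $\Gamma$ and considers
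\begin{align*}
\RG_{\Iw}(\cE)&=\RG(G_K,D\hot\RG(X,\cE)),\\
H^i_{la}(\cE)&=H^i(G_K,C^{an}(\Gamma,\RG(X,\cE))).
\end{align*}
The second line gives the derived locally analytic vectors of the $H$-cohomology of $\cE$. Precise definitions are in Section \ref{sec:defs}.

Most of what is known concerns the cyclotomic tower. There Kedlaya, Pottharst and Xiao proved that $\RG_{\Iw}(\cE)$ is perfect \cite{KPX14}. Their finiteness theorem for families also gives coadmissibility when $\Gamma$ is abelian. Schneider and Steingart recently proved perfectness for $K$-analytic modules along the Lubin--Tate tower, over the $K$-analytic distribution algebra \cite{SS26}. The study of non-abelian towers was proposed by Kedlaya and Pottharst \cite{KP16}, and Z\"ahringer \cite{Zah17} set up a conjectural non-commutative Iwasawa theory over $D$. On the side of analytic vectors, Berger and Colmez \cite{BC16} and Porat \cite{Por24} showed that $(U_n^H)^{la}$ is a line for the cyclotomic tower. Steingart \cite{Ste24} computed the non-zero higher analytic vectors of $U_n^H$ and $\fB_e^H$ in that case, and observed how differently two almost $\CC_p$-representations can behave.

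We treat all bundles and all towers. Write $\cE^*=\QQ_p(1)\otimes\cE^\vee$.

\begin{introtheorem}[see Theorems \ref{thm:duality} and \ref{thm:perfect}]\label{thm:1}
Let $\cE$ be a $G_K$-equivariant vector bundle on $X$.
\begin{enumerate}[(i)]
\item $\RG_{\Iw}(\cE)$ is quasi-isomorphic to a bounded complex of finitely generated projective $D$-modules.
\item Its cohomology lies in degrees $1$ and $2$. The module $H^1_{\Iw}(\cE)$ has rank $[K:\QQ_p]\rk\cE$, and $H^2_{\Iw}(\cE)$ is finite dimensional over $\QQ_p$.
\item The cup product identifies $H^{2-i}_{la}(\cE^*)$ with the continuous dual of $H^i_{\Iw}(\cE)$.
\end{enumerate}
\end{introtheorem}

The algebra $D$ is a limit of Banach algebras $D_r$. Over each $D_r$ we obtain finiteness from Fontaine's structure theory, which reduces the question to $V$ and $\CC_p$, and from Sen's method, which works with non-commutative coefficients. The size of the resulting complexes grows with $r$. To obtain finite generation over $D$ itself, and to control $H^2_{\Iw}$, we prove the following.

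\begin{introtheorem}[see Theorem \ref{thm:bound} and Proposition \ref{prop:sharp}]\label{thm:2}
Let $d$ be the dimension of the inertia subgroup of $\Gamma$. If $\mu\geq0$ and all slopes of $\cE$ are at most $\mu$, then
$$\dim_{\QQ_p}(H^0(X,\cE)^H)^{la}\leq\rk\cE\cdot\binom{\lceil(d+1)\mu\rceil+d}{d}.$$
For all $d,n\geq1$ there is an extension $K_\infty/K$ for which equality holds with $H^0(X,\cE)=t^{-n}U_n\subset\fB_e$ and $\mu=n$.
\end{introtheorem}

In particular every analytic vector of $\fB_e^H=\bigcup_n(t^{-n}U_n)^H$ lies in a finite dimensional representation of $\Gamma$. By contrast, $\widehat K_\infty^{la}$ is a field of convergent power series in $\dim\Gamma-1$ variables \cite{BC16}.

The proof of Theorem \ref{thm:2} starts from the fact that the Sen operator kills $\widehat K_\infty^{la}$. A lift of it to $\Bdr^+$ can thus be divided by $t$. Adjoining this new derivation to the Lie algebra of inertia produces a vector bundle $\cT$ on $X$, which plays the role of a tangent bundle. A theorem of Sen implies $\cT\cong\cO(1/d)$. The $k$-th derivatives of analytic sections therefore lie in bundles whose slopes decrease linearly with $k$, and a count of degrees gives the bound. This argument is modelled on the classical Pl\"ucker formula and on Hartshorne's finiteness theorem for formal sections along a subvariety with ample normal bundle \cite{Har68}.

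The two theorems explain the variation observed in \cite{Ste24}. To an almost $\CC_p$-representation $W$, Fontaine's theory attaches a bundle $\cE_+$ with positive slopes and a bundle $\cE_-$ with negative slopes (Theorem \ref{thm:fontaine}). Both vanish for $W=\CC_p(n)$, while $\cE_+\cong\cO(n)$ for $W=U_n$ with $n\geq1$.

\begin{introtheorem}[see Theorem \ref{thm:classification}]\label{thm:3}
For every almost $\CC_p$-representation $W$ the spaces $(W^H)^{R^ila}$ are admissible locally analytic representations of $\Gamma$. They have corank $[K:\QQ_p]\rk\cE_-$ for $i=0$ and $[K:\QQ_p]\rk\cE_+$ for $i=1$, and they vanish for $i\geq2$. Moreover
$$(W^H)^{R^1la}=0\iff(W^H)^{la}\text{ is dense in }W^H\iff\cE_+=0.$$
\end{introtheorem}

The last condition does not involve the tower. For $W=\CC_p$ we find that the field $\widehat K_\infty^{la}$ is admissible, and even a closed subrepresentation of some $C^{an}(\Gamma,\QQ_p)^n$. We also describe the Bloch--Kato exponential on analytic vectors (Corollary \ref{cor:exp}).

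For semilinear $\CC_p$-representations the vanishing of higher analytic vectors is known by work of Porat \cite{Por24} and Gao--Porat--Poyeton \cite{GPP26}, following Pan \cite{Pan22}. We need a version of it over each $D_r$, which we prove directly. The introduction of \cite{GPP26} mentions forthcoming work of Ponsinet, Rodrigues Jacinto and Steingart on Iwasawa theory for general towers via analytic prismatization. We have not seen that work.

\section{Notation and preliminaries}

We keep $K_\infty/K$, $\Gamma$ and $H$ as above. The Lie algebra of the inertia subgroup of $\Gamma$ is denoted by $\gi$, and $d=\dim\gi\geq1$. Group cohomology is continuous cohomology. Unadorned tensor products of vector spaces are over $\QQ_p$, and $P'$ is the continuous dual of $P$.

Closed subspaces of $\QQ_p$-Banach spaces have closed complements. Hence an exact complex of Banach spaces is contractible and stays exact under $P\hot-$ for every Banach space $P$. We use this freely, in particular for complexes of continuous cochains.

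\begin{lem}\label{lem:resolution}
The $\ZZ_p[[G_K]]$-module $\ZZ_p$ has a resolution $Q_\bullet$ of length $2$ by finitely generated projective modules.
\end{lem}
\begin{proof}
The minimal projective resolution by compact modules has length $2$ and satisfies $\Hom(Q_i,S)=H^i(G_K,S)$ for simple $S$. By local duality and the Euler characteristic formula this space has dimension at most $c\dim_{\mathbb F_p}S$, where $c=[K:\QQ_p]+2$. So $Q_i$ is generated by $c$ elements.
\end{proof}

For a Banach representation $M$ of $G_K$ we put $\bC(M)=\Hom_{\ZZ_p[[G_K]]}(Q_\bullet,M)$. This complex computes $H^*(G_K,M)$, and its terms are functorial direct summands of $M^c$.

\subsection{Distribution algebras}
The following facts are from \cite[\S\S3--7]{ST03}. Fix a uniform open normal subgroup $\Gamma_0\subset\Gamma$. Then $D=\varprojlim_rD_r$, where $r\in p^{\QQ}\cap(1/p,1)$ tends to $1$. The $D_r$ are noetherian Banach algebras, flat over $\Lambda=\ZZ_p[[\Gamma]]$ and over $D$. The transition maps are injective and flat with dense image. The algebra $D_r$ is free of rank $[\Gamma:\Gamma_0]$ on both sides over $D_r(\Gamma_0)$, and $D_r(\Gamma_0)\otimes F$ is a domain for every finite $F/\QQ_p$. Finitely generated $D_r$-modules are canonically Banach spaces, and their submodules are closed.

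A $D$-module is \emph{coadmissible} if it is the limit $M=\varprojlim M_r$ of finitely generated $D_r$-modules compatible under base change. In that case $\varprojlim^1M_r=0$. We put
$$\rk M=[\Gamma:\Gamma_0]^{-1}\rk_{D_r(\Gamma_0)}M_r,$$
which is independent of $r$. The duals $M'=\varinjlim M_r'$ are the \emph{admissible} locally analytic representations, and $\cork M':=\rk M$.

We fix a faithful finite dimensional representation $V_0$ of $\Gamma$ and only use $r$ so close to $1$ that $V_0$ is a $D_r$-module.

\subsection{Almost $\CC_p$-representations}
Let $X$ be the Fargues--Fontaine curve of $(\QQ_p,\CC_p^\flat)$. Its completed local ring at $\infty$ is $\Bdr^+$, with uniformiser $t$, and $X\setminus\{\infty\}=\operatorname{Spec}\fB_e$. Every vector bundle is a sum of stable bundles $\cO(\lambda)$ with $\lambda\in\QQ$, and slopes add in tensor products \cite{FF18}. Equivariant sheaves always carry a continuous action of $G_K$.

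A Banach representation $W$ is an \emph{almost $\CC_p$-representation} if $W/V_1\cong\CC_p^a/V_2$ for some $a$ and some finite dimensional subrepresentations $V_1,V_2$. These form an abelian category, on which the height $h(W)=\dim V_1-\dim V_2$ is well defined and additive \cite{Fon03}. By a \emph{$\CC_p$-representation} we mean a finite dimensional semilinear one. By a \emph{torsion representation} we mean a $\Bdr^+$-module of finite length with a continuous semilinear action, that is, an equivariant torsion coherent sheaf.

\begin{thm}[Fontaine]\label{thm:fontaine}
The functor $\RG(X,-)$ is an equivalence between the bounded derived categories of equivariant coherent sheaves and of almost $\CC_p$-representations. It sends $V\otimes\cO$ to $V$, a torsion sheaf to its stalk at $\infty$, and rank to height. Every almost $\CC_p$-representation has a canonical filtration
$$W_-\subset W_\infty\subset W_+\subset W$$
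such that $W_-=H^1(X,\cE_-)$, the quotient $W_\infty/W_-$ is a torsion representation, $W_+/W_\infty=H^0(X,\cE_+)$, and $W/W_+$ is finite dimensional. Here $\cE_-$ and $\cE_+$ are equivariant vector bundles with strictly negative and strictly positive slopes respectively.
\end{thm}
\begin{proof}
See \cite[Theorem A and the discussion after it]{Fon20}. There $W$ corresponds to a complex with $\cE_-$ as cohomology in degree $-1$ and a sheaf with non-negative slopes in degree $0$. The Harder--Narasimhan filtration of the latter gives the remaining steps.
\end{proof}

We call $W$ \emph{$H$-acyclic} if $H^j(H,W)=0$ for all $j\geq1$.

\begin{lem}\label{lem:acyclic}
The representations $W_-$, $W_\infty/W_-$ and $W_+/W_\infty$ are $H$-acyclic, and $W_-$ is a quotient of a torsion representation by an $H$-acyclic one.
\end{lem}
\begin{proof}
Since $\widehat K_\infty$ is perfectoid, $\CC_p$-representations are $H$-acyclic, and hence so are torsion representations. Since $H$ has $p$-cohomological dimension at most $1$, the definition now shows that $H^j(H,-)$ vanishes on all almost $\CC_p$-representations for $j\geq2$.

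To treat $H^1(H,H^0(X,\cE_+))$ we may assume that $\cE_+$ is semistable of slope $a/b>0$. Then $\cE_+\otimes\cO(-a/b)=V\otimes\cO$ for some $V$, so $\cE_+$ is a direct summand of $V\otimes\cO(a/b)$. The vanishing of $H^1(H,V\otimes(\Bcris^+)^{\varphi^b=p^a})$ is \cite[Proposition 7.1.2]{FF18}; see also \cite{Pon20}. Finally, for $n\gg0$ the bundle $\cE_-(n\infty)$ has positive slopes and
$$0\to H^0(X,\cE_-(n\infty))\to\cE_-(n\infty)/\cE_-\to W_-\to0$$
is exact.
\end{proof}

\subsection{Analytic vectors and Iwasawa cohomology}\label{sec:defs}
The group $G_K$ acts through $\Gamma$ on every Banach left $D_r$-module. We apply this to $D_r$ and to $D_r'$, the latter with $(b\lambda)(a)=\lambda(ab)$. Then $\varinjlim D_r'=C^{an}(\Gamma,\QQ_p)$ with the action by right translation. The derived locally analytic vectors of a Banach representation $Y$ of $\Gamma$ are
$$Y^{R^ila}=H^i(\Gamma,C^{an}(\Gamma,Y))=\varinjlim_rH^i(\Gamma,D_r'\hot Y),$$
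with $\Gamma$ acting by left translation. They vanish for $i\geq1$ if $Y$ is finite dimensional \cite{RJRC22}.

\begin{defn}
For a Banach representation $W$ of $G_K$, or a bounded complex of such, we set
$$\RG_{\Iw}(W)=\varprojlim_r\bC(D_r\hot W),\qquad H^i_{la}(W)=\varinjlim_rH^i(G_K,D_r'\hot W).$$
\end{defn}

The first is a complex of right $D$-modules and is exact in $W$. We always have $H^0_{la}(W)=(W^H)^{la}$. If $W$ is $H$-acyclic, then so is $D_r'\hot W$, and inflation gives $H^i_{la}(W)=(W^H)^{R^ila}$ for all $i$.

For an equivariant coherent sheaf $\cE$ let $\check C(\cE)$ be its \v Cech complex for a fixed cover of the adic curve by two $G_K$-stable affinoids. It is a two-term complex of Banach representations computing $\RG(X,\cE)$. It is exact in $\cE$ and carries cup products. We write $\RG_{\Iw}(\cE)$, $H^i_{la}(\cE)$ and $P\hot\cE$ for the objects formed from $\check C(\cE)$. For a bundle $\cE$ and $n\gg0$, the complex $\check C(\cE)$ is linked by continuous equivariant quasi-isomorphisms to
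\begin{equation}\label{eq:twoterm}
\bigl[H^0(X,\cE(n\infty))\to\cE(n\infty)/\cE\bigr],
\end{equation}
so this complex of almost $\CC_p$-representations may be used in its place.

\section{Galois cohomology with coefficients in distributions}

\subsection{Sen's method}
The first part of the next proposition is Sen's theory over Banach algebras \cite{Sen93}; compare \cite[\S3]{BC08}. We recall the argument to make clear that it does not use commutativity.

\begin{prop}\label{prop:sen}
Let $Z$ be a $\CC_p$-representation and let $A=D_r(\Gamma_0)$. There are a finite Galois extension $F/K$, an $F$-structure $Z_F\subset Z$ and an element $\Delta\in A\otimes\End_F(Z_F)$ with the following properties.
\begin{enumerate}[(i)]
\item For every Banach left $D_r$-module $P$, the complex $P\otimes Z_F\xrightarrow{\Delta}P\otimes Z_F$ computes $H^*(G_F,P\hot Z)$, functorially in $P$.
\item Viewed as a square matrix over $A$, the element $\Delta$ is invertible over the skew field of fractions of $A$.
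\end{enumerate}
\end{prop}
\begin{proof}
Choose $F\supset\mu_{2p}$ such that the image $\bar g\in\Gamma$ of each $g\in G_F$ lies in $\Gamma_0$ and satisfies $\|\bar g-1\|\leq p^{-3}$. Put $F_\cyc=F(\mu_{p^\infty})$ and $H_F=\Gal(\overline K/F_\cyc)$. A unit $m\in A\hot\CC_p$ defines a cocycle $c_g=m^{-1}\bar g\,g(m)$, where $g(m)$ refers to the action on $\CC_p$. We start with $m=1$.

Suppose that $\|c_g-1\|\leq\varepsilon\leq p^{-3}$ on $H_F$. Choose an open subgroup $H_1\subset H_F$ on which $\|c_g-1\|\leq\varepsilon/p^2$. By \cite{Tat67} there is $\alpha\in\CC_p^{H_1}$ with $|\alpha|\leq p$ and $\sum_{g\in H_F/H_1}g(\alpha)=1$. The element $m_1=\sum g(\alpha)c_g$, summed over coset representatives, satisfies $\|m_1-1\|\leq p\varepsilon$. Replacing $m$ by $mm_1$ replaces $\varepsilon$ by $\varepsilon/p$. In the limit we obtain $c|_{H_F}=1$.

Let $\gamma$ generate $\Gal(F_\cyc/F)$ and put $u=c_\gamma\in A\hot\widehat F_\cyc$. Tate's normalised trace gives $\widehat F_\cyc=F\oplus F^\perp$, with $\gamma-1$ invertible on $F^\perp$. When $F$ is replaced by higher layers of $F_\cyc$, the norms of the projections and of $(\gamma-1)^{-1}$ stay bounded, while $u$ tends to $1$. So we may assume that $u-1$ is small compared with these norms. Let $u^\perp$ be the component of $u$ in $A\hot F^\perp$. Multiplying $m$ on the right by $1+(1-\gamma)^{-1}u^\perp$ divides $\|u^\perp\|$ by at least $p$. In the limit we obtain $u\in A\otimes F$.

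By classical Sen theory, after passing to a still higher layer, $Z$ has a $G_F$-stable $F$-structure $Z_F$ on which $H_F$ acts trivially and $\gamma$ acts by an operator $u_Z$ close to $1$. Put $\Delta=u\otimes u_Z-1$. Multiplication by $m$ shows that $P\hot Z$ is $H_F$-acyclic, with invariants
$$(P\otimes Z_F)\oplus(P\hot F^\perp\otimes_FZ_F).$$
The action of $\gamma$ becomes $(u\otimes u_Z)\gamma$. On the second summand $(u\otimes u_Z)\gamma-1$ is a small perturbation of $\gamma-1$, hence invertible. This proves (i).

We claim that $u\notin F$. Otherwise we divide $m$ by its image in $\CC_p$ under the augmentation of $A$ and obtain $c=1$. Then $mV_0$ spans $\CC_p\otimes V_0$ and is fixed by $G_F$. By \cite{Sen80} inertia acts on $V_0$ through a finite quotient, contrary to our assumption on $K_\infty$.

Now triangularise $u_Z$ over a finite extension $F_1/F$. Then $\Delta$ becomes triangular with diagonal entries $\lambda u-1$, where $\lambda\in F_1$. These are non-zero elements of the domain $A\otimes F_1$. Hence $\Delta$ is injective on $A\otimes Z_F$. This gives (ii), as $A$ is a noetherian domain.
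\end{proof}

\begin{cor}\label{cor:sen}
Let $Z$ be a $\CC_p$-representation. The $D_r$-module $H^i(G_K,D_r\hot Z)$ vanishes for $i\neq1$. For $i=1$ it is finitely generated, of rank zero and of projective dimension at most $1$. Moreover $H^i(G_K,D_r'\hot Z)=0$ for $i\geq1$.
\end{cor}
\begin{proof}
The cohomology of $G_K$ is a direct summand of that of $G_F$. By (ii) the matrix $\Delta$ is injective on column vectors and on row vectors over $D_r$, with cokernels of rank zero. Its action on $D_r'\otimes Z_F$ is the transpose of its action on row vectors. The latter is injective with closed image, so the former is surjective.
\end{proof}

\subsection{Admissibility}
In this subsection $W$ is either an almost $\CC_p$-representation or the complex $\check C(\cE)$ of an equivariant bundle. In the second case we put $h(W)=\rk\cE$.

\begin{prop}\label{prop:basechange}
There is a quasi-isomorphism $P_r^\bullet\to\bC(D_r\hot W)$ from a bounded complex of finitely generated projective right $D_r$-modules. For any such map and any Banach left $D_r$-module $P$, the induced map
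$$P_r^\bullet\otimes_{D_r}P\to\bC(P\hot W)$$
is a homotopy equivalence of complexes of Banach spaces.
\end{prop}
\begin{proof}
If $W$ is finite dimensional, the terms of $\bC(D_r\otimes W)$ are finitely generated projective. If $W=\CC_p$, the complex is perfect by Corollary \ref{cor:sen}. The first assertion follows by exactness in $W$ and \eqref{eq:twoterm}.

The cone of the quasi-isomorphism is a bounded exact complex of Banach $D_r$-modules. Each term is a topological direct summand of $D_r\hot Y$ for some Banach space $Y$. Continuous $D_r$-linear maps out of $D_r\hot Y$ are the same as continuous linear maps out of $Y$, so they lift along continuous surjections of Banach modules. Hence the cone has a continuous $D_r$-linear contraction. Applying $-\hot_{D_r}P$ gives the second assertion.
\end{proof}

\begin{thm}\label{thm:admissible}
The modules $H^i_{\Iw}(W)=\varprojlim_rH^i(G_K,D_r\hot W)$ are coadmissible. The representations $H^i_{la}(W)$ are admissible and vanish for $i\geq2$, and
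\begin{equation}\label{eq:euler}
\cork H^1_{la}(W)-\cork H^0_{la}(W)=[K:\QQ_p]\,h(W).
\end{equation}
For finite dimensional $V$ we have $H^i_{la}(V)=H^i(H,V)^{la}$, and the dual of this space is finitely generated over $D$.
\end{thm}
\begin{proof}
For $s>r$, Proposition \ref{prop:basechange} gives a homotopy equivalence $P_s^\bullet\otimes_{D_s}D_r\simeq P_r^\bullet$, canonical up to homotopy. By flatness the modules $H^i(P_r^\bullet)$ are compatible under base change, and so are the modules
$$M^i_r(W):=H^{-i}(\Hom_{D_r}(P_r^\bullet,D_r)).$$
The transition maps on the terms of $\bC(D_r\hot W)$ have dense image. So $\varprojlim^1$ vanishes both on the terms and on the cohomology, which proves the first assertion.

The complex $P_r^\bullet\otimes_{D_r}D_r'$ is the continuous dual of $\Hom_{D_r}(P_r^\bullet,D_r)$, whose differentials have closed image. Hence $H^i(G_K,D_r'\hot W)=M_r^i(W)'$. It follows that $H^i_{la}(W)$ is dual to the coadmissible module $M^i(W)=\varprojlim M^i_r(W)$. Short exact sequences in $W$ give long exact sequences of the modules $M^i$.

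Let $V$ be finite dimensional with a stable lattice $T$. Then $\bC(D_r\otimes V)=\bC(\Lambda\otimes T)\otimes_\Lambda D_r$. By Shapiro's lemma $\bC(\Lambda\otimes T)\otimes_\Lambda C(\Gamma,\QQ_p)$ computes $H^*(H,V)$. Flatness gives $M^i(V)=D\otimes_\Lambda H^i(H,V)'$. This module is finitely generated, and it is dual to $H^i(H,V)^{la}$ by \cite[Theorem 7.1]{ST03}. It vanishes for $i\geq2$. The terms of $\bC(\Lambda\otimes T)$ are free over the local ring $\ZZ_p[[\Gamma_0]]$, so their ranks can be read off from $\bC(\ZZ_p[\Gamma/\Gamma_0]\otimes T)$. Thus \eqref{eq:euler} for $V$ is Tate's Euler characteristic formula.

For a torsion representation, Corollary \ref{cor:sen} shows that $H^i_{la}=0$ for $i\geq1$ and that $H^0_{la}$ has corank zero. The vanishing for $i\geq2$ and formula \eqref{eq:euler} now follow in general from the long exact sequences and \eqref{eq:twoterm}.
\end{proof}

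\subsection{Duality}
The antipode $g\mapsto g^{-1}$ of $D_r$ identifies the $G_K$-module $D_r'$ with the contragredient of $D_r$. We make this identification in order to form cup products. Let
$$\tau\colon H^1(G_K,\CC_p)\to H^2(G_K,\QQ_p(1))=\QQ_p$$
be the boundary map of the fundamental exact sequence
\begin{equation}\label{eq:fundamental}
0\to\QQ_p(1)\to U_1\to\CC_p\to0.
\end{equation}
Lemma \ref{lem:acyclic} for the cyclotomic tower gives $H^2(G_K,U_1)=0$. Hence $\tau\neq0$.

\begin{lem}\label{lem:dualityC}
For a $\CC_p$-representation $Z$, the cup product followed by $\tau$ induces an isomorphism
$$H^0(G_K,D_r'\hot Z^\vee)\cong H^1(G_K,D_r\hot Z)'.$$
\end{lem}
\begin{proof}
Use the notation of the proof of Proposition \ref{prop:sen}. Running that proof for $D_r'\hot Z^\vee$ with $m^{-1}$ and the dual $F$-structure identifies $H^0(G_F,D_r'\hot Z^\vee)$ with the continuous $F$-linear forms $\lambda$ on $D_r\otimes Z_F$ such that $\lambda\circ\Delta=0$. Also $H^1(G_F,D_r\hot Z)=\operatorname{coker}\Delta$. The factors $m^{-1}$ and $m$ cancel in the cup product, which is therefore the evaluation pairing into $H^1(G_F,\CC_p)\cong F$. By Galois descent, $H^0(G_K,D_r'\hot Z^\vee)$ is the continuous $K$-linear dual of $H^1(G_K,D_r\hot Z)$, with values in the $K$-line $H^1(G_K,\CC_p)$. Composition with the non-zero form $\tau$ identifies the $K$-linear dual with the $\QQ_p$-linear one.
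\end{proof}

The proof of the next theorem follows the pattern of Liu's proof of Tate duality for $(\varphi,\Gamma)$-modules \cite{Liu08}.

\begin{thm}\label{thm:duality}
For every equivariant vector bundle $\cE$ the cup product induces isomorphisms
$$H^{2-i}(G_K,D_r'\hot\cE^*)\cong H^i(G_K,D_r\hot\cE)',\qquad H^{2-i}_{la}(\cE^*)\cong H^i_{\Iw}(\cE)'.$$
\end{thm}
\begin{proof}
The second map is the colimit of the first. Call $\cE$ \emph{good} if the first map is bijective for all $i$. Continuous duality is exact on finitely generated $D_r$-modules. So if two terms of a short exact sequence of bundles are good, the third is good.

The bundles $V\otimes\cO$ are good. This is local Tate duality for the perfect complex $\bC(\Lambda\otimes T)$ of $\Lambda$-modules \cite[\S1.6]{FK06}, tensored with $D_r'$.

Next let $0\to\cE_1\to\cE_2\to Z\to0$ be exact, where $\cE_1,\cE_2$ are bundles and $Z$ is a $\CC_p$-representation. The dual sequence is $0\to\cE_2^*\to\cE_1^*\to Z^\vee\to0$. The pairing
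$$\cE_1^*\times\cE_2\to\QQ_p(1)\otimes\cO(\infty)$$
restricts to the given pairings on $\cE_j^*\times\cE_j$ and induces $Z^\vee\times Z\to\CC_p$ on the quotients. The sections of $\QQ_p(1)\otimes\cO(\infty)$ are $U_1$. Hence the two long exact sequences are compatible up to sign with the cup products, provided we pair $Z^\vee$ and $Z$ by means of $\tau$. By Lemma \ref{lem:dualityC}, Corollary \ref{cor:sen} and the five lemma, $\cE_1$ is good if and only if $\cE_2$ is good.

We may thus replace $\cE$ by $\cE(n\infty)$ and assume that its slopes are non-negative. Put $W=H^0(X,\cE)$ and choose $W/V_1\cong\CC_p^a/V_2$. The fibre product $\widetilde W$ of $W$ and $\CC_p^a$ over this quotient fits into exact sequences
$$0\to V_2\to\widetilde W\to W\to0,\qquad0\to V_1\to\widetilde W\to\CC_p^a\to0.$$
By Theorem \ref{thm:fontaine} and the first sequence, $\widetilde W$ corresponds to an extension $\widetilde\cE$ of $\cE$ by $V_2\otimes\cO$. In particular $\widetilde\cE$ is a vector bundle. The second sequence gives $0\to V_1\otimes\cO\to\widetilde\cE\to\CC_p^a\to0$. So $\widetilde\cE$ is good, and therefore $\cE$ is good.
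\end{proof}

\section{Analytic sections of vector bundles}

\subsection{The Sen bundle}
We use two facts about the Sen operator $\Theta\in(\CC_p\otimes\gi)^{G_K}$ of $K_\infty/K$. This is the element that acts on $\CC_p\otimes V$ as the usual Sen operator, for every finite dimensional representation $V$ of $\Gamma$.
\begin{enumerate}[(a)]
\item No non-zero $\QQ_p$-linear form on $\gi$ vanishes on $\Theta$ \cite[Theorems 11 and 12]{Sen80}.
\item As a differential operator, $\Theta$ kills $\widehat K_\infty^{la}$ \cite[\S6]{BC16}.
\end{enumerate}

To have $t$ at our disposal we also use the tower $\widetilde K_\infty=K_\infty(\mu_{p^\infty})$, and we mark the objects attached to it by a tilde. The surjection $\tilde\gi\to\gi$ sends $\widetilde\Theta$ to $\Theta$. Let $Y$ be a finite free $\Bdr^+$-module with a continuous semilinear action of $G_K$. We write $Y^{pa}$ for the set of elements of $Y^{\widetilde H}$ whose image in each $(Y/t^m)^{\widetilde H}$ is locally analytic for $\widetilde\Gamma$. Put $\cB=(\Bdr^+)^{pa}$. The Lie algebra $\tilde\gi$ acts on $\cB$ by derivations, and on $Y^{pa}$ compatibly with the Leibniz rule.

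\begin{lem}\label{lem:pa}
We have $\cB\cap t\Bdr^+=t\cB$, and $\cB[1/t]$ is a field. The $\cB$-module $Y^{pa}$ has a basis which is also a $\Bdr^+$-basis of $Y$. Every $G_K$-invariant element of $Y/tY$ lifts to $Y^{pa}$.
\end{lem}
\begin{proof}
Multiplication by $t$ is a closed equivariant embedding of $(\Bdr^+/t^m)(1)$ into $\Bdr^+/t^{m+1}$, and the cyclotomic character is analytic on $\widetilde\Gamma$. This proves the first claim. The inverse of an analytic unit is analytic \cite[Lemme 2.5]{BC16}, which gives the second.

By \cite[Th\'eor\`eme 3.6]{Fon04}, $Y$ descends to a free $K(\mu_{p^\infty})[[t]]$-module whose elements generate finite dimensional representations of $\Gal(K(\mu_{p^\infty})/K)$ modulo every $t^m$. This module lies in $Y^{pa}$. Its reduction is the Sen module of $Y/tY$, which contains the $G_K$-invariants. Any basis of it is a basis of $Y^{pa}$ by \cite[Proposition 2.3]{BC16}.
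\end{proof}

Applied to $Y=\Bdr^+\otimes\tilde\gi$, the lemma gives a lift $\vartheta\in\cB\otimes\tilde\gi$ of $\widetilde\Theta$. By (b) for $\widetilde K_\infty$ we have $\vartheta(\cB)\subset\cB\cap t\Bdr^+=t\cB$. Therefore
\begin{equation}\label{eq:partial}
\partial:=t^{-1}\vartheta\quad\text{satisfies}\quad\partial(\cB)\subset\cB.
\end{equation}

\begin{defn}
The \emph{Sen bundle} $\cT$ is the vector bundle on $X$ which agrees with $\gi\otimes\cO$ away from $\infty$, and whose completed stalk at $\infty$ is spanned over $\Bdr^+$ by $\gi$ and the image of $\partial$ in $\Bdr\otimes\gi$.
\end{defn}

\begin{prop}\label{prop:ample}
We have $\cT\cong\cO(1/d)$.
\end{prop}
\begin{proof}
Since $\Theta\neq0$, the quotient $\cT/(\gi\otimes\cO)$ has length one. So $\cT$ has rank $d$ and degree $1$. Suppose that it has a summand $\cO(\lambda)$ with $\lambda\leq0$. The projection onto this summand is non-zero on $\gi\otimes\cO$. Hence $\lambda=0$, and the projection is given by a non-zero form $\ell\colon\gi\to\QQ_p$. It maps $\partial$ into $\Bdr^+$, so $\ell(\Theta)=0$. This contradicts (a). Thus every summand has positive degree, and there is only one.
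\end{proof}

\subsection{Jets}
Let $\cE$ be an equivariant vector bundle and let $Y$ be its completed stalk at $\infty$. The maps $H^0(X,\cE)\to Y/t^m$ are continuous, so $(H^0(X,\cE)^H)^{la}$ embeds into $Y^{pa}$. On this subspace $\tilde\gi$ acts through $\gi$.

Fix a finite dimensional subspace $N\subset(H^0(X,\cE)^H)^{la}$, not necessarily stable under $\Gamma$, with basis $x_1,\dots,x_n$. Let $\cU_k$ be the part of degree at most $k$ of the enveloping algebra $\cU$ of $\tilde\gi$, with $\cU_{-1}=0$. Each $u\in\cU$ gives an $\cO$-linear map
$$N\otimes\cO\to\cE,\qquad s=\sum_jx_j\otimes b_j\mapsto u*s:=\sum_jb_j\,u(x_j).$$
We use the same formula for $b_j\in\Bdr$. Let $\cN_k\subset N\otimes\cO$ be the common kernel of these maps for $u\in\cU_{k-1}$. Then $\cN_0=N\otimes\cO$, and the elements of $\cU_k$ define an injection
$$\sigma_k\colon\cN_k/\cN_{k+1}\hookrightarrow\mathcal Hom(\Sym^k\gi\otimes\cO,\cE).$$

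\begin{lem}\label{lem:symbol}
The image of $\sigma_k$ lies in the subsheaf $\mathcal Hom(\Sym^k\cT,\cE)$.
\end{lem}
\begin{proof}
This is a condition on the completed stalk at $\infty$. Let $s=\sum x_j\otimes b_j$, with $b_j\in\Bdr^+$, satisfy $\cU_{k-1}*s=0$. We must show that $\sigma_k(s)(v_1\cdots v_k)\in Y$ for all $v_1,\dots,v_k\in\tilde\gi\cup\{\partial\}$, where $\sigma_k(s)$ is extended $\Bdr$-linearly.

Choose a basis of $Y^{pa}$ as in Lemma \ref{lem:pa}. An element $v\in\cB[1/t]\otimes\tilde\gi$ acts on $Y^{pa}[1/t]$ in the natural way. Let $v^\circ$ be the operator which instead applies $v$ to the coordinates in the chosen basis. The difference $v^\circ-v$ is $\cB[1/t]$-linear. By the Leibniz rule we can write
$$v_1^\circ\cdots v_k^\circ=\sum_{|\alpha|\leq k}c_\alpha u_\alpha,$$
where the $u_\alpha$ are the ordered monomials in a basis of $\tilde\gi$ and the $c_\alpha$ are $\cB[1/t]$-linear endomorphisms of $Y^{pa}[1/t]$. For $|\alpha|=k$ the $c_\alpha$ are scalars, namely the coefficients of $v_1\cdots v_k$ in $\cB[1/t]\otimes\Sym^k\tilde\gi$. Extending the $c_\alpha$ linearly to $Y[1/t]$, we get
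$$\sum_jb_j\,v_1^\circ\cdots v_k^\circ(x_j)=\sum_\alpha c_\alpha(u_\alpha*s)=\sigma_k(s)(v_1\cdots v_k).$$
By \eqref{eq:partial} each $v_i^\circ$ preserves $Y^{pa}$. So the left hand side lies in $Y$.
\end{proof}

\begin{lem}\label{lem:constants}
If $b\in\cB[1/t]\cap\Frac\fB_e$ is killed by $\tilde\gi$, then $b\in\QQ_p$.
\end{lem}
\begin{proof}
Let $L=W(\overline{\mathbb F}_p)[1/p]$. Its algebraic closure $\overline L\subset\CC_p$ lifts equivariantly to $\Bdr^+$. Let $S\subset\Bdr$ be the additive group of elements whose image in each $\Bdr/t^m\Bdr^+$ is fixed by some open subgroup of the inertia group of $G_K$. Then $b\in S$ and $\overline L\subset S$.

Consider a non-zero element of $S$ of valuation $j$. Its leading term in $\CC_p(j)$ is fixed by an open subgroup of inertia. By \cite{Tat67} we have $j=0$, and the leading term lies in $\overline L$. Subtracting it leaves an element of $S\cap t\Bdr^+$, which must be zero. Hence $S=\overline L$.

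Write $b=x/y$ with $x,y\in\fB_e$. The map $L(b)\otimes_L\Bcris\to\Bdr$ is injective \cite[Th\'eor\`eme 4.2.4]{Fon94}, so $by=x$ forces $b\in L$. Applying $\varphi$ to this equation gives $\varphi(b)=b$.
\end{proof}

\begin{lem}\label{lem:wronskian}
We have $\cN_k=0$ for $k\gg0$.
\end{lem}
\begin{proof}
Otherwise the ranks of the $\cN_k$ stabilise at a positive value, and the linear system
$$\sum_jb_j\,u(x_j)=0\qquad(u\in\cU)$$
has a non-zero solution $(b_j)\in\Bdr^n$. Choose one with minimal support and normalise one of its entries to be $1$. It is the only solution with this support and normalisation.

The vectors $u(x_j)$ lie in the generic fibre of $\cE$, which is a $\Frac\fB_e$-structure on $Y[1/t]$. They also lie in $Y^{pa}[1/t]$, which is a $\cB[1/t]$-structure. So the system is defined over both subfields of $\Bdr$, and by uniqueness the $b_j$ belong to both. For $v\in\tilde\gi$ we have
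$$\sum_jv(b_j)\,u(x_j)=v\Bigl(\sum_jb_j\,u(x_j)\Bigr)-\sum_jb_j\,(vu)(x_j)=0.$$
Thus $(v(b_j))$ is a solution with smaller support, hence zero. Lemma \ref{lem:constants} gives $b_j\in\QQ_p$. The equation for $u=1$ now contradicts the linear independence of the $x_j$.
\end{proof}

\subsection{The bound}

\begin{thm}\label{thm:bound}
Let $\mu\geq0$ be an upper bound for the slopes of $\cE$ and let $m=\lceil(d+1)\mu\rceil$. Then
$$\dim_{\QQ_p}(H^0(X,\cE)^H)^{la}\leq\rk\cE\cdot\binom{m+d}{d}.$$
\end{thm}
\begin{proof}
It suffices to bound $n=\dim N$. Let $g_k$ be the rank of $\cN_k/\cN_{k+1}$. By Lemma \ref{lem:wronskian} we have $\sum g_k=n$. The bundle $\mathcal Hom(\Sym^k\cT,\cE)$ has rank $a_k=\rk\cE\cdot\binom{k+d-1}{d-1}$, and its slopes are at most $\mu-k/d$ by Proposition \ref{prop:ample}. So Lemma \ref{lem:symbol} gives $g_k\leq a_k$ and
$$0=\deg(N\otimes\cO)=\sum_k\deg(\cN_k/\cN_{k+1})\leq\sum_kg_k\Bigl(\mu-\frac kd\Bigr).$$
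In other words $\sum kg_k\leq d\mu n$.

Put $a=\sum_{k\leq m}a_k=\rk\cE\cdot\binom{m+d}{d}$. The monomials of degree at most $m$ in $d$ variables have average degree $dm/(d+1)$, as one sees by homogenising them. Hence $\sum_{k\leq m}ka_k\geq d\mu a$. If $n>a$, the inequalities $g_k\leq a_k$ and $m+1>d\mu$ give
$$\sum_kkg_k\geq\sum_{k\leq m}ka_k+(m+1)(n-a)>d\mu n.$$
This is a contradiction, so $n\leq a$.
\end{proof}

The extremal examples are built from ratios of Lubin--Tate periods. For $d=1$ these ratios appear in the study of the anticyclotomic tower \cite{Poy24,Wei26}.

\begin{prop}\label{prop:sharp}
Let $K/\QQ_p$ be unramified of degree $d+1$. Let $K_\infty$ be the subfield with group $\cO_K^\times/\ZZ_p^\times$ of the Lubin--Tate extension attached to $p$. Then Theorem \ref{thm:bound} is an equality for $\cE=\cO(n\infty)$ and $\mu=n$, for every $n\geq0$.
\end{prop}
\begin{proof}
The tower is totally ramified of dimension $d$. Let $t_0\in\Bcris^+$ be the Lubin--Tate period \cite{Col02}. It lies in $t\Bdr^+$ and satisfies $\varphi^{d+1}(t_0)=pt_0$ and $g(t_0)=\chi_{LT}(g)t_0$. Put $t_i=\varphi^i(t_0)$. The product $t_0\cdots t_d$ lies in $U_1\cap t\Bdr^+=\QQ_pt$. Let $S$ be the $K$-span of the elements
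$$t_0^{a_0-n}\cdots t_d^{a_d-n},\qquad a_i\geq0,\quad a_0+\dots+a_d=(d+1)n.$$
They lie in $t^{-n}\Bcris^+$. They are eigenvectors for pairwise distinct characters of $\cO_K^\times$, all trivial on $\ZZ_p^\times$. So $S$ is a representation of $\Gamma$ with $\dim_KS=\binom{(d+1)n+d}{d}$.

The Frobenius acts semilinearly on $S$ with $\varphi^{d+1}=1$. By Galois descent $\dim_{\QQ_p}S^{\varphi=1}=\dim_KS$. Finally $S^{\varphi=1}\subset t^{-n}U_n=H^0(X,\cO(n\infty))$, and finite dimensional representations of $\Gamma$ are locally analytic.
\end{proof}

\section{Main results}

We first pass from the algebras $D_r$ to $D$.

\begin{lem}\label{lem:projective}
Let $M$ be a finitely generated coadmissible $D$-module such that every $M_r$ is projective. Then $M$ is projective.
\end{lem}
\begin{proof}
Choose an exact sequence $0\to I\to D^n\to M\to0$. The splittings over $D_r$ form a torsor under the Banach space $\Hom_{D_r}(M_r,I_r)$. For $s>r$ the map
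$$\Hom_{D_s}(M_s,I_s)\to\Hom_{D_s}(M_s,I_r)=\Hom_{D_r}(M_r,I_r)$$
has dense image, because $M_s$ is finitely generated projective and $I_s\to I_r$ has dense image. So $\varprojlim^1$ of these spaces vanishes, and there is a compatible system of splittings.
\end{proof}

\begin{prop}\label{prop:perfectC}
The complex $\RG_{\Iw}(\CC_p)$ is perfect over $D$. There is an exact sequence of admissible representations
$$0\to\widehat K_\infty^{la}\to\Pi\to C^{an}(\Gamma,\QQ_p)^n\to0$$
in which $\Pi$ is a direct summand of a finite power of $C^{an}(\Gamma,\QQ_p)$.
\end{prop}
\begin{proof}
Recall that $M^i(W)$ denotes the dual of $H^i_{la}(W)$. The sequence \eqref{eq:fundamental} gives an exact sequence
$$M^1(\QQ_p(1))\to M^0(\CC_p)\to M^0(U_1).$$
The first term is finitely generated by Theorem \ref{thm:admissible}, and the last is finite dimensional by Theorem \ref{thm:bound}. Hence $M^0(\CC_p)$ is finitely generated. By Lemma \ref{lem:dualityC} the module $H^1_{\Iw}(\CC_p)$ is also dual to $H^0_{la}(\CC_p)$. So it is isomorphic to $M^0(\CC_p)$ up to the antipode, and it is finitely generated as well.

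Choose an exact sequence $0\to J\to D^n\to H^1_{\Iw}(\CC_p)\to0$. By Corollary \ref{cor:sen} each $J_r$ is projective, and we may take $P_r^\bullet=[J_r\to D_r^n]$ in degrees $0$ and $1$. Put $J^\vee=\varprojlim\Hom_{D_r}(J_r,D_r)$. Since $M^1(\CC_p)=0$, dualising gives an exact sequence
\begin{equation}\label{eq:resolution}
0\to D^n\to J^\vee\to M^0(\CC_p)\to0.
\end{equation}
Thus $J^\vee$ is finitely generated, and it is projective by Lemma \ref{lem:projective}. The same then holds for $J=\Hom_D(J^\vee,D)$. As $\RG_{\Iw}(\CC_p)$ has cohomology only in degree $1$, it is perfect. The continuous dual of \eqref{eq:resolution} is the asserted sequence.
\end{proof}

\begin{thm}\label{thm:perfect}
Let $W$ be an almost $\CC_p$-representation and let $\cE$ be an equivariant vector bundle.
\begin{enumerate}[(i)]
\item The complexes $\RG_{\Iw}(W)$ and $\RG_{\Iw}(\cE)$ are perfect over $D$.
\item For every finite dimensional representation $V$ of $\Gamma$ we have
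$$\RG_{\Iw}(\cE)\otimes_D^{\mathbb L}V\simeq\RG(G_K,V\otimes\cE).$$
\item We have $H^i_{\Iw}(\cE)=0$ for $i\neq1,2$, and $\rk H^1_{\Iw}(\cE)=[K:\QQ_p]\rk\cE$. If $\mu\geq0$ and all slopes of $\cE$ are at least $-\mu$, then
$$\dim_{\QQ_p}H^2_{\Iw}(\cE)\leq\rk\cE\cdot\binom{\lceil(d+1)\mu\rceil+d}{d}.$$
\end{enumerate}
\end{thm}
\begin{proof}
If $W$ is finite dimensional, the terms of $\RG_{\Iw}(W)$ are finitely generated projective. The case $W=\CC_p$ is Proposition \ref{prop:perfectC}. Exactness in $W$ and \eqref{eq:twoterm} give (i).

Let $P^\bullet\to\RG_{\Iw}(\cE)$ be a quasi-isomorphism from a bounded complex of finitely generated projective modules. By flatness and Theorem \ref{thm:admissible} we may take $P_r^\bullet=P^\bullet\otimes_DD_r$ in Proposition \ref{prop:basechange}. This gives (ii), since $V$ is a $D_r$-module for $r$ close to $1$.

By Theorem \ref{thm:duality} the module $H^i_{\Iw}(\cE)$ is dual to $H^{2-i}_{la}(\cE^*)$. So (iii) follows from Theorems \ref{thm:admissible} and \ref{thm:bound} applied to $\cE^*$.
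\end{proof}

We now turn to the analytic vectors of almost $\CC_p$-representations, using the filtration of Theorem \ref{thm:fontaine}.

\begin{thm}\label{thm:classification}
Let $W$ be an almost $\CC_p$-representation.
\begin{enumerate}[(i)]
\item The representations $(W^H)^{R^ila}$ are admissible and vanish for $i\geq2$. Their coranks for $i=0$ and $i=1$ are $[K:\QQ_p]\rk\cE_-$ and $[K:\QQ_p]\rk\cE_+$ respectively.
\item The closure of $(W^H)^{la}$ in $W^H$ contains $W_\infty^H$ with finite codimension.
\item The following are equivalent: $(W^H)^{R^1la}=0$; the subspace $(W^H)^{la}$ is dense in $W^H$; $\cE_+=0$.
\end{enumerate}
\end{thm}
\begin{proof}
The functor $H^1_{la}$ is right exact by Theorem \ref{thm:admissible}, and it vanishes on torsion representations by Corollary \ref{cor:sen}. By Lemma \ref{lem:acyclic} it vanishes on $W_-$, and hence on $W_\infty$. Since $h(W_\infty)=-\rk\cE_-$, formula \eqref{eq:euler} gives $\cork H^0_{la}(W_\infty)=[K:\QQ_p]\rk\cE_-$.

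By Theorem \ref{thm:bound} the space $H^0_{la}(W_+/W_\infty)$ is finite dimensional. So $H^0_{la}(W_\infty)$ has finite codimension in $H^0_{la}(W_+)$. By \eqref{eq:euler}, $H^1_{la}(W_+)=H^1_{la}(W_+/W_\infty)$ has corank $[K:\QQ_p]\rk\cE_+$.

Put $V=W/W_+$. As $W_+$ is $H$-acyclic, the sequence $0\to W_+^H\to W^H\to V^H\to0$ is exact, and $(W_+^H)^{R^ila}=H^i_{la}(W_+)$. We obtain the vanishing for $i\geq2$ and an exact sequence
\begin{equation}\label{eq:fiveterm}
0\to H^0_{la}(W_+)\to(W^H)^{la}\to V^H\to H^1_{la}(W_+)\to(W^H)^{R^1la}\to0.
\end{equation}
This proves (i). It also shows that $(W_\infty^H)^{la}$ has finite codimension in $(W^H)^{la}$.

For (ii) it remains to see that $(W_\infty^H)^{la}$ is dense in $W_\infty^H$. If $Z$ is a $\CC_p$-representation, then $Z^H$ has a $\widehat K_\infty$-basis of analytic vectors \cite[Th\'eor\`eme 3.4]{BC16}. The $K_\infty$-span of this basis is dense and consists of analytic vectors. Density passes to an extension whenever the subobject is $H$-acyclic with $H^1_{la}=0$, because the sequences of $H$-invariants and of analytic vectors are then both exact. It therefore holds for torsion representations. By Lemma \ref{lem:acyclic} it holds for $W_-$, and then for $W_\infty$.

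If $\cE_+=0$, then $W_+=W_\infty$. By \eqref{eq:fiveterm} we have $(W^H)^{R^1la}=0$, and $(W^H)^{la}$ surjects onto $V^H$. So $(W^H)^{la}$ is dense by (ii). If $\cE_+\neq0$, then $(W^H)^{R^1la}\neq0$ by (i). Likewise $W_+^H/W_\infty^H=H^0(X,\cE_+)^H$ has non-zero higher analytic vectors, so it is infinite dimensional. By (ii), $(W^H)^{la}$ is not dense.
\end{proof}

The next statement extends \cite[Theorem 2]{Ste24}, which treats $V=\QQ_p(n)$ over the cyclotomic tower.

\begin{cor}\label{cor:exp}
Let $V$ be a finite dimensional representation of $G_K$ and let $n\geq1$. The Bloch--Kato exponential on analytic vectors
$$\delta^{la}\colon\bigl((V\otimes t^{-n}\Bdr^+/\Bdr^+)^H\bigr)^{la}\to H^1(H,V)^{la}$$
has closed image, and its kernel has dimension at most $\dim V\cdot\binom{(d+1)n+d}{d}$. Its cokernel is $((V\otimes t^{-n}U_n)^H)^{R^1la}$, which has corank $[K:\QQ_p]\dim V$.
\end{cor}
\begin{proof}
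The map $\delta^{la}$ is the boundary map for $H^*_{la}$ of
$$0\to V\to V\otimes t^{-n}U_n\to V\otimes t^{-n}\Bdr^+/\Bdr^+\to0.$$
It is a morphism of admissible representations, so its image is closed. The last term has $H^1_{la}=0$. Apply Theorems \ref{thm:bound} and \ref{thm:classification} to the middle term.
\end{proof}

\begin{rem}
Corollary \ref{cor:sen} also settles the question left open at the end of \cite{Ste24}. For a torsion representation $Z$, the cochain complex of $\Gamma$ with values in $D_r'\hot Z^H$ is exact in positive degrees for each $r$ under consideration. Being a complex of Banach spaces, it is split there. Hence the higher analytic vectors of $Z^H$ vanish as condensed groups, and not only on underlying sets.
\end{rem}

\end{document}
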